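\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[centering,totalwidth=420pt,totalheight=610pt]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\cosk}{cosk}
\DeclareMathOperator{\supp}{supp}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Alg}{\mathbf{Alg}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\W}{\mathbf W}
\newcommand{\HH}{\mathbf H}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\Seg}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\defn}[1]{\textbf{#1}}

\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Thm}[Prop]{Theorem}
\theoremstyle{definition}
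\newtheorem{Defn}[Prop]{Definition}
\newtheorem{Rk}[Prop]{Remark}

\begin{document}
\title[The structures formed by weak $n$-categories]{The structures of each dimension\\ formed by weak $n$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We form the weak $n$-categories of Batanin and Leinster, and the homomorphisms between them, into a weak $k$-category, for every $n$ and every $2\le k\le n+1$. Its $2$-cells are transformations which are degenerate in dimensions at most $n-k$. In particular, weak $n$-categories form a weak $(n+1)$-category, and tricategories form a weak $4$-category. To obtain the coherence data we first construct a nerve for weak $n$-categories, one dimension at a time. We then show that this nerve identifies their homotopy theory with that of the $(n,n)$-categories defined by iterated complete Segal spaces.
\end{abstract}

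\section{Introduction}

One expects $n$-dimensional categories to be the objects of a structure of dimension $n+1$, but structures of smaller dimension are often easier to use. Bicategories form a tricategory; they also form a $2$-category, whose $2$-cells, the \emph{icons} of~\cite{Lack}, exist only between homomorphisms agreeing on objects. Garner and Gurski~\cite{GG} carried this one dimension higher. They formed tricategories into a bicategory, whose $2$-cells compare homomorphisms agreeing on $0$- and $1$-cells, and into a tricategory, whose $2$-cells compare homomorphisms agreeing on $0$-cells. They did not construct the next term, a four-dimensional structure with unrestricted $2$-cells, and their method of writing out every cell and axiom is not available for general $n$.

Here we construct the whole sequence in every dimension:
\[
\text{\emph{For $2\le k\le n+1$, weak $n$-categories form a weak $k$-category.}}
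\]
Weak $n$-categories are understood in the algebraic sense of Batanin and Leinster~\cite{Batanin,Leinster}, which for $n=3$ includes tricategories. The $1$-cells are the weak homomorphisms of~\cite{Garner}, and the $2$-cells compare homomorphisms which agree in dimensions at most $n-k$.

A statement of this kind has content only if one also says what the hom-objects are, and Theorem~\ref{main} does so. Both its formulation and its proof rest on a second result, Theorem~\ref{comparison}:
\[
\text{\emph{Algebraic weak $n$-categories model the homotopy theory of $(n,n)$-categories.}}
\]
Here an $(n,n)$-category is a suitably truncated $n$-fold complete Segal space.

The closest earlier work on the first statement is that of Bourke and Lobbia~\cite{BL}, who form $\mathbf{Gray}$-categories into semi-strict $4$-categories. Their objects are semi-strict, and their morphisms are much stricter than trihomomorphisms. In general dimension, Garner~\cite{Garner} obtains a category of homomorphisms, and Cheng and Gurski~\cite{CG} obtain two-dimensional totalities of partially strict higher categories.

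The second statement is known for bicategories~\cite{LP,Campbell}, and for tricategories it can be approached through $\mathbf{Gray}$-categories~\cite{Ferrer,Haugseng15}. For general $n$, a nerve for a related algebraic definition was proposed by Cottrell~\cite{Cottrell}, but we know of no comparison theorem. The analogue for groupoids is Grothendieck's homotopy hypothesis. Henry~\cite{Henry} reduced it to a conjecture on pushouts, Henry and Lanari~\cite{HL} settled dimension three, and a recent preprint~\cite{OpenAI} proves it in general. That proof descends through the dimensions while holding the lower cells fixed, and ours shares this feature. However, it depends on the invertibility of all cells, and we do not use its results.

We should say what is not proved. The dimension $n$ is finite throughout. We do not treat the lax homomorphisms allowed in~\cite{GG}. For $k\ge3$ our higher cells are strict maps out of certain cylinders, and we characterise them up to equivalence; we do not match them one by one with the pseudo-icons of~\cite{GG} or the tritransformations of~\cite{GPS}.

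The paper is arranged as follows. Section~\ref{sec:category} recalls weak $n$-categories and their homomorphisms. Section~\ref{sec:towards} collects the facts we need about Segal objects and states the two theorems. Section~\ref{sec:nerve} constructs the nerve in $n$ stages, each of which later supplies the hom-objects for one value of $k$. Section~\ref{sec:spaces} shows that attaching a cell to a weak $n$-category is a homotopy pushout. We deduce the comparison theorem in Section~\ref{sec:comparison}, and build the $k$-categories in Section~\ref{sec:final}.

\textbf{Notation.}\ \ We use the language of $\infty$-categories~\cite{HTT}, write $\Map$ for mapping spaces, and regard sets as discrete spaces. Questions of size are handled by passing to a larger universe.

\section{A category of weak $n$-categories}\label{sec:category}

Fix $n\ge1$. Unless otherwise stated, globular sets are $n$-dimensional. We write $D_i$ for the $i$-globe and $\partial D_i$ for its boundary. An \emph{$i$-boundary} in $G$ is a map $b\colon\partial D_i\to G$, and a \emph{filler} of $b$ is an $i$-cell with that boundary. The fillers of $b$ and the cells above them form an $(n-i)$-globular set $G(b)$. We write $G_{<i}$ for the part of $G$ below dimension $i$.

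A map of globular sets is a \defn{trivial fibration} if it is surjective on the fillers of each $i$-boundary, and bijective on them when $i=n$. Equivalently, it lifts against $\partial D_i\to D_i$ for $0\le i\le n+1$, where by convention $\partial D_{n+1}\to D_{n+1}$ is the codiagonal $D_n\sqcup_{\partial D_n}D_n\to D_n$.

Let $T$ be the monad for strict $n$-categories. The \emph{globular sums} are the globular sets associated with planar trees. Those of dimension at most $r$, with the strict functors $T\sigma\to T\pi$, form the category $\Theta_r$. An \emph{$n$-operad} is a monad $P$ with a cartesian monad morphism $P\to T$. The cells of $P1$ are its \emph{operations}, and each has a globular sum as its \emph{arity}. The operations of dimension at most $i$ form an $i$-operad $P_{\le i}=P_{<i+1}$.

\begin{Defn}
An $n$-operad $P$ is \defn{admissible} if:
\begin{itemize}
\item[(O1)] Its only $0$-dimensional operation is the identity;
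\item[(O2)] $P1\to T1$, and hence each $PG\to TG$, is a trivial fibration;
\item[(O3)] For $0<i<n$, the operad $P_{\le i}$ is freely generated over $P_{<i}$ by a set of $i$-dimensional operations.
\end{itemize}
\end{Defn}

Condition (O3) says that a $P_{\le i}$-algebra is an $i$-globular set $G$ with a $P_{<i}$-structure on $G_{<i}$, together with an $i$-cell $\rho(t)$ for each generator $\rho$ of arity $\pi$ and each $t\colon\pi\to G$. The boundary of $\rho(t)$ is prescribed by the source and target of $\rho$.

Leinster's initial $n$-operad with contraction~\cite[Chapter 9]{Leinster} is admissible, by its dimensionwise construction~\cite{Cheng}. So are the operads for bicategories and for the algebraic tricategories of~\cite{Gurski}; see also~\cite{Griffiths}. Indeed, tricategories are presented by operations whose arities are globular sums and by equations between $3$-dimensional operations of equal arity, which gives an operad satisfying (O1) and (O3). By coherence~\cite[Chapter 10]{Gurski}, the canonical functor from the free tricategory on a globular set to the free $\mathbf{Gray}$-category, and thence to the free $3$-category, is a triequivalence. Its codomain has no non-identity equivalences, so it is a trivial fibration.

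We fix an admissible $P$, call its algebras \defn{weak $n$-categories}, and write $\Alg$ for the category of these and their strict maps. Let $\D_r$ be the category whose objects are the globular sums of dimension at most $r$, and whose morphisms are the strict maps $P\sigma\to P\pi$. A morphism is \emph{inert} if it comes from a map of globular sets. A presheaf $Y$ on $\D_r$ is \emph{Segal} if $Y(\pi)\simeq\lim_{D_i\to\pi}Y(D_i)$ for all $\pi$, the limit being over the cells of $\pi$. By the nerve theorem~\cite{Berger02,Weber}, the $P_{\le r}$-algebras may be identified with the set-valued Segal presheaves on $\D_r$, and we do so without comment.

A strict map is \defn{cellular} if it is a finite composite of pushouts of coproducts of the maps $P\partial D_i\to PD_i$, for $0\le i\le n+1$. The functor $A\mapsto A_{<i}$ has a right adjoint, so attaching cells of dimension at least $i$ leaves $A_{<i}$ unchanged. Hence any strict map factors as a cellular map followed by a trivial fibration: for $i=0,\dots,n+1$ in turn, attach an $i$-cell $(b,x)$ for each $i$-boundary $b$ and each filler $x$ of its image. Applied to $\emptyset\to A$, this yields $\epsilon\colon QA\to A$.

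\begin{Defn}[\cite{Garner}]
A \defn{homomorphism} from $A$ to $B$ is a strict map $F\colon QA\to B$. Its lift $F^\sharp\colon QA\to QB$ is defined recursively on generators by $F^\sharp z=(F^\sharp\partial z,Fz)$. The composite of homomorphisms $F$ and $G$ is $GF^\sharp$.
\end{Defn}

We have $\epsilon F^\sharp=F$, $\epsilon^\sharp=1$ and $(GF^\sharp)^\sharp=G^\sharp F^\sharp$, so homomorphisms form a category. The same recursion lifts any algebra map $h\colon(QA)_{<r}\to B_{<r}$ to a map $h^\sharp$ into $(QB)_{<r}$. For tricategories, Garner shows that these homomorphisms are equivalent, in a bicategorical sense, to the trihomomorphisms of~\cite{GPS}.

\begin{Defn}
Choose operations of $P$ giving identities, and binary composites of $(i+1)$-cells along $i$-cells. For parallel $n$-cells let $x\sim y$ mean $x=y$. For parallel $i$-cells with $i<n$, let it mean that there are $u\colon x\to y$ and $v\colon y\to x$ with $vu\sim1_x$ and $uv\sim1_y$. A strict map $f\colon A\to B$ is a \defn{weak equivalence} if it is injective on parallel $n$-cells and, for each boundary $b$ in $A$, every filler of $fb$ is related by $\sim$ to the image of a filler of $b$.
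\end{Defn}

\section{Towards a $k$-category of weak $n$-categories}\label{sec:towards}

Let $\V_m$ be the $\infty$-category of $m$-fold complete Segal spaces. Thus $\V_0$ consists of spaces, and $\V_{m+1}\subset\Fun(\Delta^\op,\V_m)$ consists of the complete Segal objects $Z$ for which $Z_0$ is a space. Each $Z\in\V_m$ has an underlying $m$-globular space $UZ$, whose $i$-cells are the maps $D_i\to Z$. In terms of hom-objects, $(UZ)(x,y)=U(Z(x,y))$.

A globular space is \emph{truncated} if its spaces of fillers in the top dimension are discrete. We call $Z\in\V_m$ an \defn{$(m,m)$-category} if $UZ$ is truncated, and write $\Cat_m$ for the $\infty$-category of these. A \emph{Segal category} is a Segal object $Y\colon\Delta^\op\to\V_m$ for which $Y_0$ is a set.

We shall use the following facts. For (S1) and (S4) see~\cite{Rezk10,BSP,BR,Haugseng18}.
\begin{itemize}
\item[(S1)] $\V_m$ is presentable and cartesian closed, and its coproducts are computed levelwise. The sets and the $(m,m)$-categories form accessibly reflective exponential ideals in it. The inclusion of $\V_{m+1}$ in $\Fun(\Delta^\op,\V_m)$ has a left adjoint $L$.
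\item[(S2)] For $Z\in\V_{m+1}$ and $v\in\V_m$, the simplicial space $\Map(v,Z_\bullet)$ is a complete Segal space; it is a limit of simplicial spaces which are so by~\cite[Lemma 2.8]{JFS}. Hence, by~\cite{Rezk01}, if $J\to J'$ is the nerve of an equivalence of categories, then $L$ inverts the map of levelwise copowers $J\cdot v\to J'\cdot v$.
\item[(S3)] For a Segal category $Y$, the map $Y\to LY$ is essentially surjective and an equivalence on hom-objects. A map in $\V_{m+1}$ with these two properties is an equivalence~\cite[\S1.2]{Lurie}. In particular, $L$ preserves finite products of Segal categories.
\item[(S4)] The multisimplicial nerve of a \emph{gaunt} strict $m$-category, one whose only invertible cells are identities, lies in $\Cat_m$. For each globular sum $\theta$ of dimension at most $m$ and each $Z\in\V_m$, we have $\Map(T\theta,Z)\simeq\Map(\theta,UZ)$. The resulting action of $\Theta_m$ gives the composition in $Z$.
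\end{itemize}

A map of truncated globular spaces is a \defn{trivial fibration} if, for each boundary, the induced map on spaces of fillers is surjective on components, and is bijective in the top dimension. Such maps are closed under composition.

\begin{Lem}\label{recognise}
Let $\phi\colon Z\to Z'$ be a map in $\Cat_m$, and $g\colon G\to UZ$ a trivial fibration from a globular set. If $U\phi\circ g$ is a trivial fibration, then $\phi$ is an equivalence.
\end{Lem}

\begin{proof}
For $m=0$, both $g$ and $\phi g$ are bijections. For $m>0$, the map $\phi$ is essentially surjective because $\phi g$ is. Each object of $Z$ is equivalent to one coming from $G$, so by induction, applied to the globular sets $G(x,y)$, the map $\phi$ is an equivalence on hom-objects. Now use (S3).
\end{proof}

In the next section we construct a nerve $N_rA$ for each weak $n$-category $A$ and each $0\le r\le n$. It keeps $A_{<r}$ as it is, and replaces $A(b)$, for each $r$-boundary $b$, by an $(n-r,n-r)$-category. Thus $N=N_0$ takes values in $\Cat_n$. The maps between two such nerves form an $(n-r,n-r)$-category $[Z,Z']$, which for $r=0$ is the usual functor category. We can now state our results.

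\begin{Thm}\label{comparison}
The functor $N\colon\Alg\to\Cat_n$ inverts precisely the weak equivalences, and exhibits $\Cat_n$ as the $\infty$-categorical localisation of $\Alg$ at them.
\end{Thm}

\begin{Thm}\label{main}
Let $2\le k\le n+1$, put $r=n+1-k$, and let $P'$ be any admissible $k$-operad. There is a large $P'$-algebra $\W_k$ with the following properties, in which $N\W_k$ denotes its nerve as a weak $k$-category.
\begin{itemize}
\item[(i)] Its objects are the weak $n$-categories and its $1$-cells are the homomorphisms. Every operation on $1$-cells is given by their strictly associative composition.
\item[(ii)] A $2$-cell $F\Rightarrow G$ can exist only if $F$ and $G$ agree on cells of dimension less than $r$.
\item[(iii)] The hom-object of $N\W_k$ from $A$ to $B$ is $[N_rQA,N_rB]$, and composition is induced by that of maps of nerves, as in Definition~\ref{def:H}.
\item[(iv)] $N\W_{n+1}$ is the $(n+1,n+1)$-category of all small $(n,n)$-categories. A homomorphism is an equivalence in $\W_{n+1}$ just when it is a weak equivalence $QA\to B$.
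\end{itemize}
\end{Thm}

By Theorem~\ref{comparison} in dimension $k$, property (iii) determines $\W_k$ up to weak equivalence.

\section{From weak $n$-categories to Segal objects}\label{sec:nerve}

The obstacle to forming a nerve is that a weak $n$-category has many ways of composing each diagram. We remove this ambiguity from the top dimension downwards. Only (O1) and (O2) are used in this section.

Let $\C_r$ be the quotient of $\D_r$ which identifies two morphisms if they agree on cells of dimension less than $r$ and have the same image in $\Theta_r$. By (O2), a morphism $\sigma\to\pi$ of $\C_r$ amounts to a morphism of $\Theta_r$, together with a lifting of its restriction $\sigma_{<r}\to T\pi$ through $P\pi$. Thus $\C_n=\D_n$, the category $\C_0$ is terminal, and $\D_{r-1}$ is a full subcategory of $\C_r$.

\begin{Defn}
Put $\PP_r=\Fun(\C_r^\op,\V_{n-r})$. Let $\Seg_r\subset\PP_r$ consist of the Segal presheaves $Z$ such that $Z(D_i)$ is a set for $i<r$ and $Z(D_r)\in\Cat_{n-r}$. Let $\Mod\subset\PP_n$ consist of the Segal presheaves of spaces $Y$ whose underlying globular space $UY$ is truncated.
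\end{Defn}

So $\Seg_n=\Alg$ and $\Seg_0=\Cat_n$. Each $\Seg_r$ is accessibly reflective in $\PP_r$, by (S1). The restriction of $Z\in\Seg_r$ to $\D_{r-1}$ is a $P_{<r}$-algebra $Z_{<r}$, its \emph{skeleton}. The fibres $Z(b)$ of $Z(D_r)$ over the $r$-boundaries of the skeleton are its \emph{hom-objects}. The Segal condition says that
\begin{equation}\label{segal}
Z(\pi)\simeq\coprod_{t\colon\pi_{<r}\to Z_{<r}}\ \prod_{x\in\pi_r}Z(t\partial x).
\end{equation}
Hence a map in $\Seg_r$ is an equivalence if it is so on skeleta and on hom-objects. We write $UZ$ for the truncated $n$-globular space which agrees with $Z_{<r}$ below dimension $r$ and has $(UZ)(b)=U(Z(b))$.

Fix $0\le s<n$ and put $m=n-s-1$. We shall construct a functor $\PP_{s+1}\to\PP_s$. For $\pi\in\D_s$, let $\pi[p]$ be the globular sum obtained by replacing each $s$-cell $x$ by a string of $(s+1)$-cells
\[(x,0)\to(x,1)\to\dots\to(x,p).\]
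There are inert maps $\iota_a\colon\pi\to\pi[p]$ for $0\le a\le p$. They agree below dimension $s$, and together they cover the cells of dimension at most $s$. Parallel $(s+1)$-cells of $T(\pi[p])$ are equal. For each $s$-cell $c$ of $T\pi$ and each $a\le a'$, there is an $(s+1)$-cell $\iota_ac\to\iota_{a'}c$, obtained by pasting the cells $(x,a)\to(x,a')$ in the shape of $c$.

Let $\E$ be the following category. Its objects are pairs $(\pi,[p])\in\D_s\times\Delta$. A morphism $(\sigma,[l])\to(\pi,[p])$ consists of a map $\alpha\colon[l]\to[p]$, and of maps $f_0,\dots,f_l\colon\sigma\to\pi$ in $\D_s$ having a common image in $\C_s$. Composition is given by
\[(\beta,g)(\alpha,f)=\bigl(\beta\alpha,\,(g_{\alpha(a)}f_a)_a\bigr).\]
There is a projection $q\colon\E\to\C_s\times\Delta$, and constant families give a functor $\D_s\times\Delta\to\E$.

By the description of $\C_{s+1}$ and the remarks on $\pi[p]$, each $(\alpha,f)$ determines a unique morphism $d(\alpha,f)\colon\sigma[l]\to\pi[p]$ of $\C_{s+1}$ such that
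\[d(\alpha,f)\,\iota_a=\iota_{\alpha(a)}f_a\qquad(0\le a\le l).\]
By uniqueness, $d\colon\E\to\C_{s+1}$ is a functor. Writing $q_!$ for left Kan extension, we define $\Phi_s$ to be the colimit-preserving composite
\[
\PP_{s+1}\xrightarrow{\ d^*\ }\Fun(\E^\op,\V_m)\xrightarrow{\ q_!\ }\Fun(\C_s^\op\times\Delta^\op,\V_m)\xrightarrow{\ L\ }\PP_s.
\]
The next lemma says that $q_!$ makes the choice of $s$-dimensional operations immaterial without changing any value up to equivalence.

\begin{Lem}\label{key}
For every $Y\colon\E^\op\to\V_m$ and every $\pi$, the unit $Y(\pi,\bullet)\to(q_!Y)(\pi,\bullet)$ is inverted by $L$.
\end{Lem}

\begin{proof}
After applying $L$, both sides preserve colimits in $Y$. So we may suppose that $Y=\E(-,(\sigma,[l]))\cdot v$ for some $v\in\V_m$. Let $\mathcal G$ be the groupoid whose objects are the elements of $\D_s(\pi,\sigma)$, with a unique isomorphism between two of them when they have the same image in $\C_s$, and none otherwise. Then $\E((\pi,\bullet),(\sigma,[l]))$ is the nerve of $[l]\times\mathcal G$. The unit is the copower of $v$ by the nerve of the functor
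\[[l]\times\mathcal G\longrightarrow[l]\times\C_s(\pi,\sigma).\]
This functor is an equivalence of categories, so (S2) applies.
\end{proof}

\begin{Prop}\label{step}
There is an equivalence $(\Phi_sZ)(\pi)\simeq L\bigl(Z(\pi[\bullet])\bigr)$, natural in $Z\in\PP_{s+1}$ and $\pi\in\D_s$. If $Z\in\Seg_{s+1}$, then $\Phi_sZ$ lies in $\Seg_s$ and has skeleton $Z_{<s}$, and there is a natural trivial fibration $UZ\to U\Phi_sZ$.
\end{Prop}

\begin{proof}
The first claim is Lemma~\ref{key}. Let $Z\in\Seg_{s+1}$. If $\pi$ has dimension less than $s$, then $Z(\pi[\bullet])$ is constant at a set, and is unchanged by $L$. For an $s$-boundary $b$, let $Y_b$ be the fibre of $Z(D_s[\bullet])$ over $b$. This is a Segal category, whose objects are the fillers of $b$ and whose hom-objects are the $Z(x,y)$. The Segal condition for $Z$ gives
\[Z(\pi[\bullet])\simeq\coprod_{t\colon\pi_{<s}\to Z_{<s}}\ \prod_{x\in\pi_s}Y_{t\partial x}.\]
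Now $L$ preserves coproducts, and finite products of Segal categories. So $\Phi_sZ$ satisfies~\eqref{segal}, with hom-objects $LY_b$, and these lie in $\Cat_{m+1}$ by (S3). The maps $Y_b\to LY_b$ define $UZ\to U\Phi_sZ$. It is the identity below dimension $s$, surjective on components of fillers in dimension $s$, and an equivalence on spaces of fillers above dimension $s$.
\end{proof}

\begin{Defn}
The \defn{nerve at level $r$} is the functor $N_r=\Phi_r\cdots\Phi_{n-1}\colon\PP_n\to\PP_r$. It preserves colimits, and we write $K_r$ for its right adjoint.
\end{Defn}

By Proposition~\ref{step}, if $A$ is an algebra then $N_rA$ lies in $\Seg_r$ and has skeleton $A_{<r}$, and there is a natural trivial fibration $e_A\colon A\to UN_rA$. Applying Lemma~\ref{recognise} to each $A(b)$, we obtain:

\begin{Cor}\label{homwise}
Let $\phi\colon N_rA\to Z$ be a map in $\Seg_r$ such that $U\phi\circ e_A$ is a trivial fibration. Then $\phi$ is an equivalence on hom-objects. This holds in particular for $\phi=N_rf$, where $f$ is a trivial fibration of algebras.
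\end{Cor}

We next compute some nerves. A strict $n$-category $B$ is an algebra by way of $P\to T$. If $B$ is gaunt, define $B^{(r)}\in\Seg_r$ by
\[B^{(r)}(\sigma)_{p_1,\dots,p_{n-r}}=\Hom\bigl(T(\sigma[p_1]\cdots[p_{n-r}]),B\bigr),\]
where the brackets are taken in dimensions $r,r+1,\dots,n-1$, and $\C_r$ acts through $\Theta_r$. Each $B^{(r)}(\sigma)$ is the nerve of a gaunt $(n-r)$-category, so lies in $\Cat_{n-r}$ by (S4).

\begin{Lem}\label{gaunt}
For gaunt $B$ we have $N_rB\simeq B^{(r)}$, naturally in $B$, and $e_B$ becomes the identity.
\end{Lem}

\begin{proof}
This is clear for $r=n$. Regarding $B^{(s)}$ as a presheaf on $\C_s\times\Delta$, we have $d^*B^{(s+1)}=q^*B^{(s)}$. The counit $q_!q^*B^{(s)}\to B^{(s)}$ is, at each $\pi$, a retraction of the unit. So it is inverted by $L$, by Lemma~\ref{key}, and $\Phi_sB^{(s+1)}\simeq LB^{(s)}=B^{(s)}$. The triangle identity gives the statement about $e_B$.
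\end{proof}

\begin{Prop}\label{free}
For each globular sum $\pi$ and each $Z\in\Seg_r$, restriction along $\pi\to P\pi\to UN_rP\pi$ is an equivalence $\Map(N_rP\pi,Z)\to\Map(\pi,UZ)$.
\end{Prop}

\begin{proof}
Let $\pi'$ be obtained from $\pi$ by identifying parallel $r$-cells and discarding the higher cells. For each $r$-cell $x$ of $\pi'$, let $\theta_x$ be the globular sum $\pi(\partial x)$. Let $j$ be the inclusion of the inert maps in $\C_r$. Define a $\V_{n-r}$-valued presheaf on the inert maps by
\[\Gamma(\tau)=\coprod_{u\colon\tau\to\pi'}\ \prod_{x\in\tau_r}T\theta_{ux},\]
and put $W=j_!\Gamma$. For $Z\in\Seg_r$, the presheaf $j^*Z$ is the right Kan extension of its restriction to the globes. Hence, using (S4),
\begin{equation}\label{W}
\Map(W,Z)\simeq\coprod_{t\colon\pi_{<r}\to Z_{<r}}\ \prod_{x\in\pi'_r}\Map(T\theta_x,Z(t\partial x))\simeq\Map(\pi,UZ).
\end{equation}

Every morphism of $\Theta_r$ factors uniquely as a generic morphism followed by an inert one~\cite{Berger02,Weber}. Since $P\to T$ is cartesian, these factorisations lift uniquely to $\C_r$. They provide an initial object in each component of $\sigma\downarrow j$, so that
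\[W(\sigma)\simeq\coprod_{f\in\C_r(\sigma,\pi')}\ \prod_{x\in\supp f}T\theta_x,\]
where $\supp f$ is the set of $r$-cells in the image of the inert part of $f$. The same formula with $\Theta_r$ in place of $\C_r$ describes $(T\pi)^{(r)}$; this is the description of $\Theta_n$ as an iterated wreath product~\cite{Berger07}. So $W$ is the pullback of $(T\pi)^{(r)}$ along $\C_r(-,\pi')\to\Theta_r(-,\pi')$. It follows that $W$ lies in $\Seg_r$, that its skeleton is $(P\pi)_{<r}$, and that the projection $W\to(T\pi)^{(r)}$ is an equivalence on hom-objects.

Let $\phi\colon W\to N_rP\pi$ correspond under~\eqref{W} to the map $\pi\to UN_rP\pi$. On skeleta it fixes the generators, so is the identity. Its composite with $N_rP\pi\to N_rT\pi\simeq(T\pi)^{(r)}$ is the projection, since both correspond to the inclusion $\pi\to T\pi$. The map $N_rP\pi\to N_rT\pi$ is an equivalence on hom-objects, by Corollary~\ref{homwise} and (O2). Hence so is $\phi$, and $\phi$ is an equivalence.
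\end{proof}

Since $P\pi$ is the representable presheaf at $\pi$, we have $(K_rZ)(\pi)=\Map(N_rP\pi,Z)$. Proposition~\ref{free} and the naturality of $e$ therefore give:

\begin{Cor}\label{K}
If $Z\in\Seg_r$, then $K_rZ\in\Mod$ and $UK_rZ\simeq UZ$. The adjunct of $\phi\colon N_rA\to Z$ has underlying map $U\phi\circ e_A$. In particular, the unit $A\to K_rN_rA$ is a trivial fibration.
\end{Cor}

For $r=0$ the equivalence $NP\pi\to NT\pi\simeq T\pi$ is natural in $\pi\in\D_n$. So the operations of $P$ act on $K_0Z$ by composition in $Z$.

\begin{Prop}\label{weq}
A strict map $f\colon A\to B$ is a weak equivalence just when $Nf$ is an equivalence.
\end{Prop}

\begin{proof}
The unit $B\to K_0NB$ is a map of presheaves on $\D_n$. So $e_B$ preserves composites and identities, up to homotopy relative to the boundary. We claim that parallel $i$-cells satisfy $x\sim y$ just when $e_Bx$ and $e_By$ lie in the same component of their space of fillers.

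For $i=n$ this holds because $e_B$ is a trivial fibration. For $i<n$, completeness says that $e_Bx$ and $e_By$ lie in one component just when there are $(i+1)$-cells between them, in both directions, whose composites lie in the components of the identities. Such cells may be lifted to $B$, and the claim follows by descending induction.

Thus $f$ is a weak equivalence just when $e_Bf=UNf\circ e_A$ is a trivial fibration. Now apply Lemma~\ref{recognise}.
\end{proof}

\section{Models in spaces}\label{sec:spaces}

We now use (O3) to prove two statements about $\Mod$. The idea is to regard a model as an iterated algebraic injective, as Bourke does for set-valued models~\cite{Bourke}. The filtration of a pushout below follows Nikolaus~\cite{Nikolaus}, and the passage from injectives to presheaves is in the spirit of~\cite{HM}.

\begin{Prop}\label{pushout}
Let $G\to G'$ be a map of globular sets which is injective below dimension $n$. Let $A$ be an algebra with a map $G\to A$, and let $A'$ be the pushout of $A\leftarrow PG\to PG'$. Then for each $Y\in\Mod$, the map
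\begin{equation}\label{po}
\Map(A',Y)\longrightarrow\Map(A,Y)\times_{\Map(G,UY)}\Map(G',UY)
\end{equation}
is an equivalence.
\end{Prop}

\begin{Prop}\label{transfer}
Let $Y\in\Mod$, and let $p\colon G\to UY$ be a trivial fibration from a globular set. Then $G$ has an algebra structure for which $p$ underlies a map $G\to Y$ in $\Mod$. For each generator $\rho$, we may take $\rho(t)$ to be any filler of the prescribed boundary whose image lies in the component of $\rho(pt)$.
\end{Prop}

We first treat the dimensions below $n$, where the operad is free. For $0\le i<n$, let $P_i$ be the monad whose algebras are the $(n-1)$-globular sets with a $P_{\le i}$-structure on their cells of dimension at most $i$. Let $\T_i$ be the category of free $P_i$-algebras on globular sums of dimension less than $n$, so that $\T_{n-1}=\D_{n-1}$. Let $\Mod_i$ consist of the Segal presheaves of spaces on $\T_i$. Each $P_i$-algebra gives an object of $\Mod_i$, and $\Mod_0$ is the $\infty$-category of $(n-1)$-globular spaces.

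For $i>0$, let $\M_i$ be the $\infty$-category of objects $Y\in\Mod_{i-1}$ equipped, for each $i$-dimensional generator $\rho$ of arity $\pi$, with a map $\rho_Y\colon Y(\pi)\to Y(D_i)$ over $\Map(\partial D_i,UY)$. Formally, let $I$ be the category of elements of $\partial D_i$. Each $\rho$ determines a map $I\star\partial\Delta^1\to\T_{i-1}$, consisting of cocones with vertices $D_i$ and $\pi$. Let $\T'$ be obtained from $\T_{i-1}$ by attaching a copy of $I\star\Delta^1$ along each of these maps. Then $\M_i$ consists of the Segal presheaves on $\T'$, and the generators define a map $g\colon\T'\to\T_i$ which is bijective on objects.

Let $X$ be a $P_i$-algebra and $Y\in\M_i$. Since each $X(\pi)$ is a set, a map $X\to Y$ in $\M_i$ amounts to a map $h\colon X\to Y$ in $\Mod_{i-1}$, together with a path
\begin{equation}\label{paths}
h(\rho(t))\simeq\rho_Y(ht)
\end{equation}
in the appropriate space of fillers, for each $\rho$ and each $t\colon\pi\to X$.

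\begin{Lem}\label{freepart}
Let $G\to G'$ be an injection of $(n-1)$-globular sets, and $A\to A'$ a pushout of $P_iG\to P_iG'$ in $P_i$-algebras. Then $A\to A'$ is injective, and~\eqref{po} is an equivalence for each $Y\in\Mod_i$. Moreover, for $i>0$ the functor $g^*\colon\Mod_i\to\M_i$ is an equivalence.
\end{Lem}

\begin{proof}
For $i=0$, a pushout of sets along an injection is a homotopy pushout. Suppose that $i>0$ and that the lemma holds for $i-1$.

We build a chain of $P_{i-1}$-algebras. Let $A_0=A$, and let $A_1$ be the pushout of $A\leftarrow P_{i-1}G\to P_{i-1}G'$. For $l\ge1$, obtain $A_{l+1}$ from $A_l$ by attaching an $i$-cell $\rho(t)$, with the prescribed boundary, for each $\rho$ and each $t\colon\pi\to A_l$ which does not factor through $A_{l-1}$. By induction all the maps in the chain are injective. Its union is a $P_i$-algebra, in which $\rho(t)$ has its old value if $t$ lands in $A$ and is otherwise the cell just attached. This algebra has the universal property of $A'$. In particular, $A\to A'$ is injective.

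Let $Y\in\M_i$. For $l\ge1$, let $M_l$ be the space of maps $h\colon A_l\to Y$ in $\Mod_{i-1}$ equipped with paths~\eqref{paths} for those $t$ which land in $A_{l-1}$. Then $\Map_{\M_i}(A',Y)\simeq\lim M_l$, and by induction
\[M_1\simeq\Map_{\M_i}(A,Y)\times_{\Map(G,UY)}\Map(G',UY).\]
Again by induction, to lift a point of $M_l$ to $M_{l+1}$ is to choose, for each new pair $(\rho,t)$, a filler in $Y$ and a path from it to $\rho_Y(ht)$. These choices form a contractible space. So each $M_{l+1}\to M_l$ is an equivalence, and~\eqref{po} is an equivalence in $\M_i$.

Taking $A=G=\emptyset$ and $G'=\pi$ gives $\Map_{\M_i}(P_i\pi,Y)\simeq Y(\pi)$. The left side is the value at $\pi$ of the right Kan extension $g_*Y$, so the counit $g^*g_*Y\to Y$ is an equivalence. In particular $g_*Y$ is Segal, and $g^*\dashv g_*$ restricts to an adjunction between $\Mod_i$ and $\M_i$. Since $g^*$ is conservative, the unit is an equivalence too. Thus $g^*$ is an equivalence, and~\eqref{po} is an equivalence in $\Mod_i$.
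\end{proof}

To deal with dimension $n$, write $Y_{<n}$ for the restriction of $Y\in\Mod$ to $\D_{n-1}$, and $\cosk$ for right Kan extension along $\D_{n-1}\subset\D_n$. By Lemma~\ref{freepart}, for $X\in\Mod_{n-1}$ we have
\[(\cosk X)(\pi)=\Map((P\pi)_{<n},X)\simeq\Map(\pi_{<n},UX).\]
So $\cosk X$ is Segal, and each of its $n$-boundaries has a contractible space of fillers. Given a $P_{<n}$-algebra $X$ and a map $h\colon X\to Y_{<n}$, put
\[h^*Y=Y\times_{\cosk Y_{<n}}\cosk X.\]
This is Segal, and it is set-valued because $UY$ is truncated. So it is an algebra, with $(h^*Y)_{<n}=X$. For any algebra $B$ and any algebra map $u\colon B_{<n}\to X$, the fibre of $\Map(B,Y)\to\Map(B_{<n},Y_{<n})$ over $hu$ is the set of strict maps $B\to h^*Y$ extending $u$. The same holds for maps out of a globular set.

\begin{proof}[Proof of Proposition~\ref{pushout}]
We must show that a square of spaces is a pullback. It maps to the corresponding square for $A'_{<n}$, $A_{<n}$, $G'_{<n}$ and $G_{<n}$. Since $(-)_{<n}$ preserves pushouts, the latter square is a pullback by Lemma~\ref{freepart}. Fix $h\colon A'_{<n}\to Y_{<n}$. The fibres over $h$ and its images are the sets of maps from $A'$, $A$, $G'$ and $G$ to $h^*Y$ which are the canonical ones below dimension $n$. These form a pullback, by the universal property of $A'$ in $\Alg$.
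\end{proof}

\begin{proof}[Proof of Proposition~\ref{transfer}]
Suppose that $G_{<n}$ is a $P_{i-1}$-algebra and that $p$ has been made into a map of $\Mod_{i-1}$. As $p$ is a trivial fibration, we can choose cells $\rho(t)$ and paths~\eqref{paths}. Any such choice makes $G_{<n}$ a $P_i$-algebra and $p$ a map of $\M_i\simeq\Mod_i$. We arrive at a $P_{<n}$-algebra structure and a map $h\colon G_{<n}\to Y_{<n}$. Since $p$ is bijective on fillers of $n$-boundaries, $G$ is the underlying globular set of the algebra $h^*Y$.
\end{proof}

\section{From Segal objects to weak $n$-categories}\label{sec:comparison}

The last two sections combine to show that objects and maps of $\Seg_r$ can be realised algebraically.

\begin{Prop}\label{realise}
Let $0\le r\le n$.
\begin{itemize}
\item[(a)] The functor $N_r\colon\Alg\to\Seg_r$ preserves the initial object, and pushouts along cellular maps.
\item[(b)] Let $X\to X'$ be cellular, let $f\colon X\to B$ be strict, and let $\phi\colon N_rX'\to N_rB$ extend $N_rf$. Then $f$ has a strict extension $f'\colon X'\to B$ such that $N_rf'\simeq\phi$ under $N_rX$.
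\item[(c)] Let $\phi\colon N_rA\to Z$ be a map of $\Seg_r$ which is bijective on skeleta. Then there is a cellular map $A\to A'$ such that $\phi$ extends to an equivalence $N_rA'\to Z$.
\end{itemize}
\end{Prop}

\begin{proof}
For $Z\in\Seg_r$ we have $\Map(N_rA,Z)\simeq\Map(A,K_rZ)$, and $K_rZ\in\Mod$. The initial algebra is the empty presheaf. By Proposition~\ref{pushout} and the pasting of pullbacks, $\Map(-,K_rZ)$ takes pushouts along cellular maps to pullbacks. This proves (a).

For (b), we may suppose that $X'$ is obtained by attaching a single family of cells. By Proposition~\ref{pushout}, $\phi$ amounts to a choice of filler in $K_rN_rB$ for each of them. Since $B\to K_rN_rB$ is a trivial fibration, each filler lifts to $B$ up to a path, and the lifts define $f'$.

For (c), take $i=r,\dots,n$ in turn. Attach an $i$-cell for each $i$-boundary $b$ of the algebra built so far, and each component of the space of fillers of the image of $b$ in $UZ$. Finally attach an $(n+1)$-cell for each parallel pair of $n$-cells with the same image. At every stage the map to $K_rZ$ extends, by Proposition~\ref{pushout}. No stage changes the cells of lower dimension, except the last, which passes to a quotient of the $n$-cells. So $A'\to UZ$ is a trivial fibration, bijective below dimension $r$. By Corollaries~\ref{K} and~\ref{homwise}, $N_rA'\to Z$ is an equivalence.
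\end{proof}

\begin{proof}[Proof of Theorem~\ref{comparison}]
The first assertion is Proposition~\ref{weq}. For the second we use the following case of the approximation theorem~\cite[\S7.6]{Cisinski}, in its dual form. Let $F$ be a functor from a category with weak equivalences and cofibrations to a finitely cocomplete $\infty$-category. Suppose that $F$ inverts precisely the weak equivalences, and preserves the initial object and pushouts along cofibrations. Suppose also that each map $FX\to Z$, with $X$ cofibrant, is equivalent under $FX$ to the image of a cofibration. Then $F$ exhibits its codomain as the localisation.

Take the cellular maps as the cofibrations of $\Alg$. They are closed under composition and pushout, and every map is a cellular map followed by a weak equivalence. By Propositions~\ref{weq} and~\ref{realise}(a), weak equivalences satisfy two-out-of-three, and cellular weak equivalences are stable under pushout. So $\Alg$ is a category with weak equivalences and cofibrations. The hypotheses on $N$ are Propositions~\ref{weq}, \ref{realise}(a) and~\ref{realise}(c), with $r=0$.
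\end{proof}

\begin{Cor}
$\Alg$ has a left proper combinatorial model structure with these weak equivalences, whose cofibrations are generated by the maps $P\partial D_i\to PD_i$.
\end{Cor}

\begin{proof}
By~\cite[\S A.2.6]{HTT}, it suffices that the weak equivalences form a perfect class, contain the trivial fibrations, and are stable under pushout along cellular maps. They are perfect because they are the maps inverted by $N\colon\Alg\to\V_n$, a functor between presentable $\infty$-categories which preserves filtered colimits. They clearly contain the trivial fibrations, and stability follows from Proposition~\ref{realise}(a).
\end{proof}

\section{A $k$-category of weak $n$-categories}\label{sec:final}

Fix $2\le k\le n+1$, and put $r=n+1-k$ and $m=n-r=k-1$. We first construct a Segal category with the desired hom-objects. We then describe its cells by strict maps, and transfer its composition to them.

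The $\infty$-category $\V_m$ acts on $\PP_r$ by pointwise product. So $\PP_r$ is enriched in $\V_m$~\cite[\S7.4]{GH}, with hom-objects characterised by
\[\Map(v,[Z,Z'])\simeq\Map(v\times Z,Z'),\]
and any family of its objects spans a Segal category~\cite[\S7]{Haugseng15}. If $Z'\in\Seg_r$, then $[Z,Z']$ is a limit of exponentials of $(m,m)$-categories, and so lies in $\Cat_m$.

For a $P_{<r}$-algebra $X$, we now write $\cosk X\in\Seg_r$ for its right Kan extension along $\D_{r-1}\subset\C_r$. It has skeleton $X$ and terminal hom-objects. For $Z\in\Seg_r$, adjointness shows that $[Z,\cosk X]$ is the set of algebra maps $Z_{<r}\to X$. Hence for $Z,Z'\in\Seg_r$ there is a decomposition
\[[Z,Z']=\coprod_{h\colon Z_{<r}\to Z'_{<r}}[Z,Z']_h,\]
and it is compatible with composition.

\begin{Defn}\label{def:H}
The Segal category $\HH_k$ has the weak $n$-categories as objects. Its hom-objects are
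\[\HH_k(A,B)=\coprod_{h\colon(QA)_{<r}\to B_{<r}}[N_rQA,N_rQB]_{h^\sharp},\]
and its composition is that of $\PP_r$.
\end{Defn}

This makes sense because the maps $h^\sharp$ include the identities and are closed under composition. By Corollary~\ref{homwise}, $N_rQB$ is the pullback of $N_rB$ along $\cosk(QB)_{<r}\to\cosk B_{<r}$. Therefore composition with $N_r\epsilon$ is an equivalence
\begin{equation}\label{homs}
\HH_k(A,B)\simeq[N_rQA,N_rB],
\end{equation}
under which $N_rF^\sharp$ corresponds to $N_rF$.

We turn to the cylinders. Fix $A$, and let $S\to QA$ be the stage in the construction of $QA$ at which the generators of dimension less than $r$ have been attached. For $Z\in\Seg_r$, the map $Z\to\cosk Z_{<r}$ is bijective on cells of those dimensions. So, by Proposition~\ref{pushout} and Corollary~\ref{K}, $\Map(N_rS,Z)$ is the set of algebra maps $h\colon(QA)_{<r}\to Z_{<r}$. Thus the objects of the coslice $N_rS/\Seg_r$ are the pairs $(Z,h)$.

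The functor $(Z,h)\mapsto[N_rQA,Z]_h$ from this coslice to $\V_m$ is accessible and preserves limits. It therefore has a left adjoint $v\mapsto v\odot A$, and we have $\emptyset\odot A=N_rS$ and $D_0\odot A=N_rQA$. The space of maps from $v\odot A$ to any $(\cosk X,h)$ is contractible, so every $v\odot A$ has skeleton $(QA)_{<r}$.

We now choose cellular maps $\partial C_i\to C_i$, for $0\le i\le m+1$, together with identifications of their nerves with $\partial D_i\odot A\to D_i\odot A$. Here $D_{m+1}=D_m$, following our convention in dimension $m$. Begin with $\partial C_0=S$ and $C_0=QA$, and put
\[\partial C_{i+1}=C_i\sqcup_{\partial C_i}C_i.\]
By Proposition~\ref{realise}(a), $N_r\partial C_{i+1}\simeq\partial D_{i+1}\odot A$. Proposition~\ref{realise}(c), applied to the map from this to $D_{i+1}\odot A$, provides $C_{i+1}$.

\begin{Defn}
The $k$-globular set $\W_k$ has the weak $n$-categories as objects. For $0\le i<m$, an $i$-cell of $\W_k(A,B)$ is a strict map $C_i\to B$, where the $C_i$ are the cylinders chosen for $A$. An $m$-cell is a class of strict maps $C_m\to B$, two such being identified when they define a map $\partial C_{m+1}\to B$ which extends to $C_{m+1}$. Sources and targets are given by restriction to $\partial C_i$.
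\end{Defn}

The next proof shows that this identification is an equivalence relation.

\begin{Prop}\label{cells}
The assignation $f\mapsto N_rf$ is a trivial fibration $\W_k(A,B)\to U\HH_k(A,B)$.
\end{Prop}

\begin{proof}
We use~\eqref{homs}. Both sides are coproducts indexed by the maps $h\colon(QA)_{<r}\to B_{<r}$, or equally by the strict maps $S\to B$, so fix one of these. For $i\le m$, an $i$-boundary on the left is a strict map $f\colon\partial C_i\to B$ under $S$. By adjointness, the fillers of its image on the right are the extensions of $N_rf$ along $N_r\partial C_i\to N_rC_i$. By Proposition~\ref{realise}(b), each component of the space of these contains the nerve of a strict extension.

The same argument for $i=m+1$ shows that two parallel maps $C_m\to B$ are identified just when they have the same image on the right. So the identification is an equivalence relation, and our map is bijective on fillers in dimension $m$.
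\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{cells} and (S3), we have a trivial fibration $p\colon\W_k\to UL\HH_k$, and $L\HH_k$ is a large $(k,k)$-category. We now apply the preceding sections with $k$ and $P'$ in place of $n$ and $P$. By Corollary~\ref{K} and Proposition~\ref{transfer}, $\W_k$ has a $P'$-algebra structure for which $p$ underlies a map $\W_k\to K_0L\HH_k$. By Corollary~\ref{homwise}, the adjunct $N\W_k\to L\HH_k$ is an equivalence. Together with (S3) and~\eqref{homs}, this proves (iii).

The one-dimensional generators of $P'$ act on $K_0L\HH_k$ by composition in $\HH_k$, and $F\mapsto N_rF^\sharp$ is a functor. So the last sentence of Proposition~\ref{transfer} allows us to interpret each of these generators as composition of homomorphisms, which gives (i). The source and target of a $2$-cell agree on $S$, which gives (ii).

For (iv) we have $r=0$, and $\HH_{n+1}$ is spanned by the objects $NQA$ in the self-enrichment of $\Cat_n$. By Proposition~\ref{realise}(c), applied to the empty algebra, every small $(n,n)$-category is equivalent to some $NA$, and so to $NQA$. This proves the first assertion. By the proof of Proposition~\ref{weq}, $F$ is an equivalence in $\W_{n+1}$ just when its image in $L\HH_{n+1}$ is one. This happens just when $NF$ is an equivalence, that is, when $F$ is a weak equivalence.
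\end{proof}

\begin{Rk}
For $k=n+1$, the cylinders can be chosen without reference to nerves. By Lemma~\ref{recognise}, $N$ preserves binary products, so $N(A\times TD_i)\simeq D_i\odot A$. We may therefore obtain $C_i$ by factoring $\partial C_i\to A\times TD_i$ as a cellular map followed by a trivial fibration. A $2$-cell $F\Rightarrow G$ is then a strict map, restricting to $F$ and $G$, out of a cellular resolution of the product of $A$ with the free arrow.
\end{Rk}

\begin{Rk}
For $k=2$, the $2$-cells can be written out. Here $N_{n-1}B$ is a pseudofunctor from $\C_{n-1}^\op$ to categories, and the morphisms of $[N_{n-1}QA,N_{n-1}B]$ are modifications. By Proposition~\ref{step}, the restriction of $N_{n-1}B$ to $\D_{n-1}$ is the strict functor sending $\pi$ to the category with nerve $B(\pi[\bullet])$. Since $\D_{n-1}\to\C_{n-1}$ is full, the modification axiom can be checked on $\D_{n-1}$.

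So a $2$-cell $F\Rightarrow G$, between homomorphisms agreeing below dimension $n-1$, is a family of $n$-cells $Fx\to Gx$, indexed by the $(n-1)$-cells $x$ of $QA$, natural in $x$ and compatible with the operations. This is the form taken, for Garner's homomorphisms, by the icons of~\cite{Lack} when $n=2$ and the ico-icons of~\cite{GG} when $n=3$.
\end{Rk}

Finally, we take $P$ to be the operad for tricategories, and for $k=2,3,4$ we take $P'$ to be the operad for bicategories, the operad for tricategories, and Leinster's $4$-operad.

\begin{Cor}
Tricategories and their homomorphisms are the $0$- and $1$-cells of a bicategory $\W_2$, a tricategory $\W_3$ and a weak $4$-category $\W_4$. The $2$-cells of $\W_2$ compare homomorphisms agreeing on $0$- and $1$-cells, and those of $\W_3$ compare homomorphisms agreeing on $0$-cells. The nerve of $\W_4$ is the $(4,4)$-category of all small $(3,3)$-categories.
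\end{Cor}

\end{document}
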